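\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boD}{\mathcal{D}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boG}{\mathcal{G}}
\newcommand{\boH}{\mathcal{H}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boN}{\mathcal{N}}
\newcommand{\boP}{\mathcal{P}}
\newcommand{\boS}{\mathcal{S}}
\newcommand{\boT}{\mathcal{T}}
\newcommand{\boV}{\mathcal{V}}
\newcommand{\boW}{\mathcal{W}}
\newcommand{\boZ}{\mathcal{Z}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
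\newtheorem{known}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Infinitely many travelling waves for the three-dimensional\\ Gross-Pitaevskii equation at every subsonic speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gross-Pitaevskii equation in dimension three has infinitely many finite energy travelling waves at every speed $0<c<\sqrt2$. These waves are not axisymmetric, and their energy is arbitrarily large. They are obtained by binding rings under tension to rings under compression. The construction uses no asymptotic regime for the speed, and no uniqueness or nondegeneracy of ground states.
\end{abstract}

\section{Introduction}

\subsection{Statement of the results}

A travelling wave of speed $c$ for the Gross-Pitaevskii equation
$$i\partial_t\Psi=\Delta\Psi+\Psi(1-|\Psi|^2)\quad\text{on }\R^N\times\R$$
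is a solution $\Psi(x,t)=u(x_1-ct,x_\perp)$. Its profile solves
\begin{equation}\tag{TWc}\label{TW}
ic\,\partial_1u+\Delta u+u(1-|u|^2)=0.
\end{equation}
We consider profiles of finite energy, normalized to tend to $1$ at infinity. They are critical points of the action $I=E-cp$, where
$$E(u)=\frac12\int|\nabla u|^2+\frac14\int(1-|u|^2)^2,\qquad p(u)=\frac12\int\langle i\partial_1u,u-1\rangle,$$
and $\langle z,z'\rangle=\Re(\bar zz')$.

Jones, Putterman and Roberts \cite{JR,JPR} predicted that such waves exist at all speeds below the speed of sound $\sqrt2$. Supersonic waves were excluded in \cite{Gr1}, and slow waves were constructed in \cite{BS,BOS,Ch}. B\'ethuel, Gravejat and Saut \cite{BGS} obtained a branch of solutions by minimizing the energy at fixed momentum, and showed that the minimizers are axisymmetric. Mari\c s \cite{Ma} then found an axisymmetric wave for every subsonic speed when $N\ge3$. In the plane, existence was proved for almost every subsonic speed by Bellazzini and Ruiz \cite{BR}, and recently for every subsonic speed by Gui, Lai, Qin and Wei \cite{GLQW}.

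These results give one wave for each speed, and leave open how many there are. The computations of Chiron and Scheid \cite{CS} show several planar branches crossing the whole subsonic range. The closest rigorous results are those of Liu and Wei \cite{LW} on multi-vortex solutions in the plane, and of Ao, Huang, Liu and Wei \cite{AHLW} on coaxial vortex rings. Both are perturbative: a given configuration of vortices yields a solution when $c$ is below a threshold which depends on that configuration. Our result covers the whole subsonic range in dimension three.

\begin{theorem}\label{main}
Let $N=3$ and $0<c<\sqrt2$. There exist $n_0$ and $C$ such that, for every integer $n\ge n_0$, equation \eqref{TW} has a finite energy solution $u_n$ with the following properties.\\
i) $u_n$ is even in $x_3$, and invariant under the rotation of angle $2\pi/n$ about the $x_1$-axis.\\
ii) $n/C\le E(u_n)\le Cn$.\\
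iii) There is no line about which $|u_n|$ is rotationally symmetric.\\
In particular, there are infinitely many geometrically distinct travelling waves of speed $c$.
\end{theorem}

\begin{remark}
The energy of $u_n$ is concentrated near a fixed number of coaxial circles. Their radii are of order $n$, and their mutual distances are of order $n^{1/3}$. Across each inner circle, $u_n$ is close to a planar travelling wave of speed $c$. Along each outer circle, it is close to a zigzag of $2n$ three-dimensional waves of least action.
\end{remark}

\begin{remark}
The construction needs a direction transverse to $x_1$ in which to close the rings, so it says nothing about multiplicity in the plane. We also leave open two questions raised in \cite{BGS}, namely the uniqueness of minimizers and the existence of sonic waves in dimension three.
\end{remark}

\subsection{Some elements in the proofs}

This subsection is informal. Two distant waves of the same speed interact as dipoles: they repel when aligned with $e_1$, and attract when side by side. This interaction is homogeneous, so that it cannot select the size of a finite cluster. We introduce a length by using periodic solutions.

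Call \emph{string} a solution which is $d$-periodic in $x_3$ and localized in $(x_1,x_2)$. If $F(d)$ is its action per period, call $F'(d)$ its \emph{tension}. A ring made of $n$ periods has radius $nd/2\pi$ and action close to $nF(d)$. It tends to shrink if its tension is positive, and to expand otherwise. We use two kinds of strings.
\begin{itemize}
\item A planar wave of action $m_2$ is a string with $F(d)=m_2d$, hence with positive tension.
\item A zigzag of three-dimensional waves of action $m_3$ has an equilibrium opening angle at which repulsion slightly exceeds attraction. This gives $F(d)\simeq2m_3+Ad^{-3}$ with $A>0$, hence a negative tension.
\end{itemize}
For $M_1$ strings of the first kind and $M_2$ of the second kind, the total action has a minimum with respect to $d$, where the tensions add up to zero. We place the rings under tension inside and the other ones outside. Curvature pulls them apart with forces of order $1/n$, and these forces are balanced by the attraction between rings at distances of order $n^{1/3}$.

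The main difficulty is that almost nothing is known about the building blocks at a general speed. They might be degenerate, or form continua. We therefore reduce the problem near the whole compact set of ground states, and use the Conley index instead of nondegeneracy. Moreover, a planar wave viewed as a string of large period has many unstable modes, which may be resonant. Real-analyticity confines the harmful resonances to finitely many periods, and Smith's inequality shows that the unstable modes do not destroy the index.

Several ideas are borrowed. Rings of many bumps appear in the work of Wei and Yan \cite{WY}, and solutions concentrated on spheres in that of Ambrosetti, Malchiodi and Ni \cite{AMN}. Musso, Pacard and Wei \cite{MPW} balance attracting and repelling chains of bumps for scalar equations with exponentially decaying, nondegenerate ground states. Working with a compact set of possibly degenerate ground states follows Byeon and Jeanjean \cite{BJ}. Our change of unknown is in the spirit of the coordinates used in \cite{JLZ}. Section \ref{ground} uses reflections as in \cite{Lo,BGS}, a minimization of brake orbit type as in \cite{AM}, and Struwe's monotonicity argument \cite{St} as in \cite{BR}. The energy estimate of \cite{GLQW} is what allows us to reach every speed.

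\subsection{Outline of the paper}

Section \ref{ground} establishes the properties of ground states in dimensions two and three. In Section \ref{semi}, we put \eqref{TW} in semilinear form and reduce it near the ground states. Section \ref{glue} contains a gluing lemma, which is applied twice. We use it in Section \ref{strings} to construct a balanced family of strings, and in Section \ref{final} to close these strings into rings.

The speed is fixed, and constants may depend on it. We write $[x]=1+|x|$, $\eta=1-|u|^2$ and $\kappa=(1-c^2/2)^{1/2}$. Maps on $\R^3$ are taken even in $x_3$, and the words \emph{even} and \emph{odd} otherwise refer to the variable $x_2$.

\section{Properties of ground states}\label{ground}

\subsection{Statement}

For $N=2,3$, let $\boV_N$ be the space of complex Lipschitz maps with finite norm
$$\sup_x\Big([x]^{N-1}|\phi|+[x]^N\big(|\nabla\phi|+|\Re\phi|\big)\Big).$$
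The action is a continuous polynomial on $1+\boV_N$, and its values are approximated by those on compactly supported truncations.

A finite energy solution $v$ is real-analytic, and all its derivatives are bounded by constants depending only on $c$ (see \cite{BGS}). Once normalized, it has the decay which defines $1+\boV_N$ (see \cite{Gr2}). By interior estimates, its derivatives of positive order are $O([x]^{-N})$. If $v$ is not constant, the Pohozaev identities (see \cite{BGS}) give
\begin{equation}\label{poho}
\int|\nabla_\perp v|^2=(N-1)I(v)>0,\qquad\int|\partial_1v|^2=E(v),\qquad p(v)>0.
\end{equation}
By analyticity, solutions of \eqref{TW} or of its linearization at $v$ are determined by their Cauchy data on a hyperplane. The second variation of the action is
$$Q_v(\phi)=\int\Big(|\nabla\phi|^2-c\langle i\partial_1\phi,\phi\rangle-\eta|\phi|^2+2\langle v,\phi\rangle^2\Big).$$
We set $\lambda_v(\phi)=\int\langle\Delta_\perp v,\phi\rangle$, where the integral is taken over $\R^3$ if $N=3$, and over the line $x_2=0$ if $N=2$.

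\begin{prop}\label{gs}
For $N=2,3$, there exists $m_N>0$ such that the set $\boG_N$ of even solutions in $1+\boV_N$ with action $m_N$ is not empty and has the following properties.\\
i) The maps $v-1$, $v\in\boG_N$, are bounded in $L^6$. Up to translations in $x_1$, every sequence in $\boG_N$ has a subsequence which converges locally uniformly to an element of $\boG_N$, with convergence of $\nabla v$ and $\eta$ in $L^2$.\\
ii) For $v\in\boG_N$, the form $Q_v$ takes negative values on even maps, and is nonnegative on the even maps in $\ker\lambda_v$. On odd maps it is nonnegative, and vanishes only on the multiples of $\partial_2v$.\\
iii) Let $\gamma:[-s_0,s_0]\to1+\boV_N$ be a $C^1$ curve of even $C^1$ maps, with $\gamma(0)=v\in\boG_N$ and $Q_v(\gamma'(0))<0$. Every continuous curve of such maps which is close enough to $\gamma$ contains a point where $I\ge m_N$.
\end{prop}

Part of ii) is a consequence of the rest.

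\begin{lemma}\label{odd}
Let $v$ be a non-constant even solution such that $Q_v\ge0$ on a hyperplane of the even maps. Then $Q_v$ takes negative values on even maps, and the assertions of ii) on odd maps hold. In particular, the Morse index of $v$ is one.
\end{lemma}

\begin{proof}
If $\phi$ is odd, then $\phi^\sharp=\operatorname{sgn}(x_2)\phi$ is even and $Q_v(\phi^\sharp)=Q_v(\phi)$. If moreover $\phi\ne0$ solves the linearized equation, then for even $\chi$,
$$Q_v(\phi^\sharp,\chi)=-2\int_{x_2=0}\langle\partial_2\phi,\chi\rangle,$$
and this linear form is not zero. Take $\phi_0=(\partial_2v)^\sharp$, and $\chi$ with $Q_v(\phi_0,\chi)<0$. Since $Q_v(\phi_0)=0$, we have $Q_v(\phi_0+t\chi)<0$ for small $t>0$.

If an odd $\phi$ had $Q_v(\phi)<0$, then $Q_v(\phi^\sharp,\phi_0)=0$, and $Q_v$ would be negative definite on the plane spanned by $\phi^\sharp$ and $\phi_0+t\chi$, for $t$ small. This is excluded. Hence $Q_v\ge0$ on odd maps, and odd null vectors solve the linearized equation. If two of them, $\phi_1$ and $\phi_2$, were independent, we could find even $\chi_j$ with $Q_v(\phi_i^\sharp,\chi_j)=-\delta_{ij}$. The maps $\phi_i^\sharp+t\chi_i$ would again span a negative plane.
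\end{proof}

\subsection{The three-dimensional case}

Set $\boP(u)=I(u)-\frac12\int|\nabla_\perp u|^2$.

\begin{known}[{\cite[Theorem 1.1 and Sections 6, 7]{Ma}}]
The infimum $m_3$ of $I$ over non-constant finite energy maps with $\boP=0$ is positive, and is achieved by an axisymmetric solution. Every minimizer is a transverse dilation of a solution. Consider a minimizing sequence, bounded by $2$ in modulus and normalized by $\int(|\partial_1u|^2+\frac12\eta^2)=1$. Up to translations and a subsequence, $\nabla u$ and $|u|-1$ converge in $L^2$ to the corresponding quantities for a minimizer.
\end{known}

\begin{proof}[Proof of Proposition \ref{gs} for $N=3$]
By \eqref{poho}, the elements $v_k$ of a sequence in $\boG_3$ are minimizers, and they satisfy $|v_k|^2\le1+c^2/4$ by \cite{BGS}. Normalize them as $\tilde v_k=v_k(x_1,\mu_kx_\perp)$, and extract a convergent subsequence. The transverse translations are bounded because $v_k$ is even in $x_2$ and $x_3$. By \eqref{poho},
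$$\mu_k^2\int\Big(|\partial_1\tilde v_k|^2-\frac12\tilde\eta_k^2\Big)=2m_3.$$
The integral has a positive limit, since the limit map is a transverse dilation of a solution. So $\mu_k$ converges in $(0,\infty)$, and i) follows with Sobolev's inequality.

We have $\boP'(v)=\lambda_v\neq0$ and $I'(v)=0$. Minimality on $\{\boP=0\}$ thus gives $Q_v\ge0$ on $\ker\lambda_v$, and ii) follows from Lemma \ref{odd}. In iii), $\lambda_v(\gamma'(0))\ne0$. Hence $\boP$ changes sign near $s=0$ along $\gamma$ and along nearby curves.
\end{proof}

\subsection{The two-dimensional case}

We need planar waves at a variational level which allows us to prove iii). We construct them using the following result.

\begin{known}[{\cite[Theorems 1.1 and 1.3]{GLQW}}]\label{glqw}
Let $N=2$, and let the speed vary in a compact subset of $(0,\sqrt2)$. Every finite energy solution satisfies $E\le C(I+\operatorname{ind})$, where $\operatorname{ind}$ is the Morse index. A sequence of solutions with converging speeds, bounded action and bounded index has a subsequence which splits into finitely many non-constant solutions. The energy and the action converge to the sums of those of the profiles.
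\end{known}

Write $t=x_2$ and $u(t)=u(\cdot,t)$, and let $\|\cdot\|$ be the $L^2$ norm in $x_1$. For a map $w$ on the line or on a circle, let $E_1(w)$ be its energy and
$$J_c(w)=E_1(w)-\frac c2\int\langle iw',w-1\rangle.$$
Then $I(u)=\int(\frac12\|\dot u\|^2+J_c(u))\,dt$. Suppose that $w=\varrho e^{i\varphi}$ has winding number $j$ and that $|\varrho-1|\le\delta$. We have $J_c(w)=E_1(w)-\frac c2\int\eta\varphi'+\pi cj$. Since $c<\sqrt2$, for $\delta$ small, locally uniformly in $c$,
\begin{equation}\label{wind}
\delta E_1(w)\le J_c(w)-\pi cj\le2E_1(w).
\end{equation}
In particular $J_c$ takes negative values. Define
$$m(c)=\inf\Big\{\int_0^\infty\Big(\frac12\|\dot u\|^2+J_c(u)^+\Big)dt:\ u-1\text{ Lipschitz with compact support},\ J_c(u(0))<0\Big\},$$
and $m_2=2m(c)$. The function $m(c)/c$ is non-increasing and upper semicontinuous, hence left continuous. If $u\in1+\boV_2$, $u(t_0)\not\equiv1$ and $J_c(u(t_0))\le0$, then
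\begin{equation}\label{cut}
\int_{t_0}^\infty\Big(\frac12\|\dot u\|^2+J_c(u)^+\Big)dt\ge m(c).
\end{equation}
This follows by truncation when $J_c(u(t_0))<0$. Otherwise, $u(t_0)$ is not a critical point of $J_c$, because dark solitons have distinct limits at $\pm\infty$, and a small perturbation brings us back to the first case.

\begin{proof}[Proof of Proposition \ref{gs} for $N=2$]
\emph{Step 1. A non-constant even solution $v$ has $I(v)\ge2m(c)$. If equality holds, then $v$ satisfies ii) and iii).}

The equation gives $J_c(v(t))=\frac12\|\dot v(t)\|^2$. By Cauchy uniqueness, $v(t)\not\equiv1$ for all $t$, and $\ddot v(0)\ne0$. Also $\dot v(t)\ne0$ for $t>0$, since otherwise $v$ would be periodic. The inequality follows from \eqref{cut} with $t_0=0$.

Assume equality, and note that $\lambda_v(\phi)=J_c'(v(0))\phi(0)$. Let $\phi\in C_c^\infty$ be even with $\lambda_v(\phi)=0$. There is a curve of even, compactly supported perturbations $u_s=v+s\phi+O(s^2)$ with $J_c(u_s(0))=0$. We have $J_c(u_s(t))=J_c(v(t))+O(|s|t)$, and $J_c(v(t))\ge t^2/C$ on bounded intervals. So the negative part of $J_c(u_s)$ has integral $O(|s|^3)$. By \eqref{cut}, $I(u_s)\ge2m(c)-O(|s|^3)$, whence $Q_v(\phi)\ge0$. Density and Lemma \ref{odd} give ii).

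By \eqref{wind}, there is $T$ such that $J_c(u(t))\ge0$ for $t\ge T$ and all $u$ near $v$. Set $\psi(u)=\min_{[0,T]}J_c(u(t))$. If $u$ is even and close to $v$, and $\psi(u)=0$, then $I(u)\ge2m(c)$ by \eqref{cut}. For small $s\neq0$, $\psi(\gamma(s))$ has the sign of $s\lambda_v(\gamma'(0))$, which is not zero. This proves iii).

\emph{Step 2. Equality is achieved for a dense set of speeds.}

Work on the circle of length $k$. Let $\boZ_\theta$ be the set of maps with $J_\theta\le0$, other than the constants of modulus one. The sublevel sets of $J_\theta$ are compact in $C^0$, and by \eqref{wind} so is $\boZ_\theta$. Hence the infimum
$$m^k(\theta)=\inf\Big\{\int_0^T\Big(\frac12\|\dot u\|^2+J_\theta(u)^++\frac1k\Big)dt:\ T>0,\ u(0)\in\boZ_\theta,\ u(T)=1\Big\}$$
is achieved for $k$ large. Moreover $\limsup_km^k(\theta)\le m(\theta)$, and $m^k(\theta)/\theta$ is non-increasing. In any given compact interval of speeds, we may therefore choose $c_k$ at which the derivative of $m^k(\theta)/\theta$ exists and is bounded independently of $k$. Let $u_k$ be a minimizer for this speed, and $J=J_{c_k}$.

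We have $J(u_k(t))>0$ for $0<t<T$, since otherwise the path could be shortened, after a change of phase if necessary. So $u_k$ solves the equation for $0<t<T$. Varying the parametrization gives
$$\frac12\|\dot u_k\|^2=J(u_k)+\frac1k,\qquad\text{so that}\qquad\int_0^T\|\dot u_k\|^2=m^k(c_k).$$
Using $u_k$ as a competitor for $\theta>c_k$, and letting $\theta\to c_k$, we get $E(u_k)\le C$.

Next, $J+C\|\cdot\|^2$ is convex. Comparing $u_k$ with the affine path between $u_k(0)$ and $u_k(\tau)$, we see that $\Xi(\tau)=\int_0^\tau J(u_k)$ satisfies $2\Xi\le\tau\Xi'+C\tau^2$. Hence $\Xi(\tau)=O(\tau^2|\ln\tau|)$, and $\|\dot u_k\|^2\to2/k$ along a sequence of times tending to $0$. Also $\|\dot u_k(T)\|^2=2/k$. Extend $u_k$ by $1$ for $t>T$, and then evenly. It solves the equation up to sources carried by the lines $t=0,\pm T$, with densities $O(k^{-1/2})$ in $L^2$. In particular, the maps $u_k$ are uniformly H\"older continuous.

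Suppose that $||u_k|-1|\le\delta$ for $|t|\le\tau$. By \eqref{wind}, the winding number of $u_k(0)$ is negative, and so is that of $u_k(t)$ for $0<t<\tau$. Since $J(u_k(t))\ge0$, \eqref{wind} gives $2E_1(u_k(t))\ge\pi c_k$. Thus $\tau\le C$. After a translation in $x_1$, a subsequence therefore converges to a non-constant even solution $v$ of finite energy, with speed $c_\infty=\lim c_k$. By \eqref{poho}, monotonicity and left continuity,
$$I(v)=\int|\partial_2v|^2\le2\liminf m^k(c_k)\le2m(c_\infty).$$

\emph{Step 3. Existence for every speed, and compactness.}

Let $c_k\ge c$ tend to $c$, and let $v_k$ be even solutions of speed $c_k$ and action $2m(c_k)\le2m(c)c_k/c$. Their index is one by Step 1, so their energy is bounded by Theorem \ref{glqw}. The last argument of Step 2 provides a non-constant even limit $v$ with $I(v)\le2m(c)$. By Step 1, $v\in\boG_2$ up to a phase.

For a sequence in $\boG_2$, this limit carries all the action. So it is the only profile in Theorem \ref{glqw}, and $\nabla v_k$ and $\eta_k$ converge in $L^2$, up to phases. It remains to bound $v_k-1$ in $L^6$, which also shows that the limit tends to $1$. The conservation laws for mass and momentum give
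$$\Delta^2\eta-2\Delta\eta+c^2\partial_1^2\eta=-\sum_{i,j}\partial_i\partial_j\big(4\langle\partial_iv,\partial_jv\rangle+\delta_{ij}\eta^2\big).$$
By Mikhlin's theorem, $\eta_k$ is bounded in $L^{4/3}$. Outside a fixed ball, $v_k=\varrho_ke^{i\varphi_k}$ with $\varrho_k\ge1/2$ and $\varphi_k\to0$ at infinity. Extend $\varphi_k$ inside the ball with bounded gradient. The current $j_k=\langle iv_k,\nabla v_k\rangle$ satisfies $\div j_k=\frac c2\partial_1\eta_k$, so
$$\Delta\varphi_k=\div\Big(\nabla\varphi_k-j_k+\frac c2\eta_ke_1\Big).$$
Outside the ball, $\nabla\varphi_k-j_k=\eta_k\nabla\varphi_k$. Hence $\nabla\varphi_k$ is bounded in $L^{4/3}$, and $\varphi_k$ is bounded in $L^4$. So $v_k-1$ is bounded in $L^4\cap L^\infty$.
\end{proof}

\section{A semilinear form of the equation}\label{semi}

\subsection{Change of unknown}

For $\Lambda>0$ and real functions $a$ and $\beta$, set
\begin{equation}\label{chart}
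u=e^{i\beta}w,\qquad w=1+a-i\Lambda\Delta\beta,\qquad f=\boD(a,\beta)=(a,\nabla a,\nabla\beta,\Delta\beta,\nabla\Delta\beta).
\end{equation}
We call $\nabla a$ and $\nabla\Delta\beta$ the \emph{top} components of the field $f$. Up to a divergence, the density of the action is
$$\frac12|\nabla w+iw\nabla\beta|^2+\frac14(1-|w|^2)^2-\frac c2\Big(\langle i\partial_1w,w-1\rangle+(1-|w|^2)\partial_1\beta\Big)=L(f)-W(f).$$
Here $L$ is quadratic, and $W$ is a sum of terms of degrees three and four, each of degree at most one in the top components. With $b=(1-\Lambda\Delta)\beta$, we have, up to a divergence,
$$L=\frac12|\nabla a|^2+\frac12|\nabla b|^2+a^2+c\,a\,\partial_1b.$$
This form is coercive because $c<\sqrt2$. Let $\boK s$ denote the field $\boD(a,\beta)$ which is critical for $\int(L(f)-s\cdot f)$. For decaying fields, the Euler-Lagrange equation is
\begin{equation}\label{eq}
f=\boK W'(f).
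\end{equation}

Let $S=(1-\Lambda\Delta)^{-1}$. The variation of $u$ is
\begin{equation}\label{lin}
\dot u=e^{i\beta}\big(\dot a-i\Lambda\Delta\dot\beta+iw\dot\beta\big).
\end{equation}
Thus, if $e^{i\beta}\mathcal R$ denotes the left-hand side of \eqref{TW}, equation \eqref{eq} means that $\Re\mathcal R=0$ and $(-\Lambda\Delta+1+a)\Im\mathcal R=0$. Since $|S(ag)|^2\le S(a^2)S(g^2)$, the operator $-\Lambda\Delta+1+a$ is inverted by a Neumann series when
\begin{equation}\label{small}
\|S(a^2)\|_\infty\ \text{is small}.
\end{equation}
This holds in $L^2$, in $L^\infty$, and in $L^\infty$ with the weights $(\sqrt\Lambda+|x|)^j$, $j\le3$, with a smallness threshold independent of $\Lambda$. Under \eqref{small}, \emph{bounded smooth solutions of \eqref{eq} give solutions of \eqref{TW}}. Moreover, the map \eqref{lin} is injective on bounded variations, and its range contains $C_c^\infty$.

\begin{lemma}\label{gauge}
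For $\Lambda$ large, every $v\in\boG_2\cup\boG_3$ has a unique representation \eqref{chart} with $\|\beta\|_\infty$ small. It satisfies \eqref{small}, and $f$ and its derivatives are $O([x]^{-N})$. The convergence in Proposition \ref{gs} i) implies the convergence of $f$ in $L^2$.
\end{lemma}

\begin{proof}
We have to solve $\beta=S(\beta+\Im(e^{-i\beta}v))$. The derivative of the expression in parentheses with respect to $\beta$ is $-a$, and $|a|\le|v-1|+|\beta|$. By the $L^6$ bound, $\|S(|v-1|^2)\|_\infty\to0$ uniformly as $\Lambda\to\infty$. So we have a contraction on a small ball of $L^\infty$, and \eqref{small} holds. The inequality $|\beta|\le S|v-1|+S|\beta|^3$ gives $\beta=O([x]^{1-N})$. Differentiating the equation, we get
$$(-\Lambda\Delta+1+a)\nabla\beta=\Im(e^{-i\beta}\nabla v).$$
The Neumann series and interior estimates give the decay of $\nabla\beta$ and of its derivatives. They also give their convergence in $L^2$, since $\beta$ converges locally by uniqueness. Finally, $\nabla w=e^{-i\beta}\nabla v-iw\nabla\beta$, and $1+a=(1-\eta-(\Lambda\Delta\beta)^2)^{1/2}$ outside a fixed ball.
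\end{proof}

We fix such a $\Lambda$, and regard planar fields as fields on $\R^3$ which do not depend on $x_3$.

The symbol of $\boK$ is obtained by inverting a $2\times2$ matrix with determinant $|\xi|^4+2|\xi|^2-c^2\xi_1^2$. At infinity it is a classical symbol of order $0$, and of order at most $-1$ outside the top-top block. Near the origin it is a homogeneous symbol of degree $0$, plus a symbol of order $1$. So $\boK$ is the convolution with a distribution $K$ such that $|\nabla^jK|\le C_j|x|^{-3-j}$ for $x\neq0$, and
\begin{equation}\label{kernel}
s\cdot K(x)s'=-(\bq(s)\cdot\nabla)(\bq(s')\cdot\nabla)G_3(x)+O(|x|^{-4})\quad\text{as }|x|\to\infty.
\end{equation}
This expansion may be differentiated. Here $G_N$ is the fundamental solution of $-\kappa^2\partial_1^2-\Delta_\perp$ on $\R^N$, and $\bq(s)=s_{\nabla\beta}-\frac c2s_ae_1$, where subscripts indicate components. Indeed, at low frequency the equations are $2a+c\partial_1\beta=s_a$ and $(\kappa^2\partial_1^2+\Delta_\perp)\beta=\div\bq(s)$.

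\subsection{Weighted spaces}

Let $\boC\subset\R^3$ be a set of centres with at most $C_0r$ points in any ball of radius $r\ge1$. Set
$$\omega(x)=\sum_{z\in\boC}[x-z]^{-3},\qquad\|f\|_{X_j}=\sup_x\ \omega(x)^{-j}\|f\|_{H^2(B(x,1))}\quad(j=1,2).$$
Our fields will be localized near a point, or periodic in $x_3$, or invariant under a rotation about the $x_1$-axis. The spaces $X_j$ consist of fields with the relevant symmetry. We denote by $\Omega$ a cell, that is, the whole space, a period slab, or a sector. The action and the pairing $(\cdot,\cdot)$ are integrals over $\Omega$. For planar fields we take $\boC=\Z e_3$ and a slab of width one.

\begin{lemma}\label{weights}
The operator $\boK:X_2\to X_1$ is bounded by a constant depending only on $C_0$. Consider sources $s_k$ bounded in $X_2$, for sets of centres which may depend on $k$.\\
i) If $s_k\to0$ in $H^2$ uniformly on balls at bounded distance from the centres, then $\|\boK s_k\|_{X_1}\to0$.\\
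ii) If $s_k\to s$ locally, then $\boK s_k\to\boK s$ locally.
\end{lemma}

\begin{proof}
The counting assumption gives $\omega\le C(1+\dist(\cdot,\boC))^{-2}$ and $\int_{B(x,r)}\omega\le Cr\ln(2r)$ for $r\ge1$. By dyadic summation, the integral of $[x-y]^{-3}\omega(y)$ over $\{\dist(y,\boC)\ge\rho\}$, or over $\{|x-y|\ge\rho\}$, is at most $C/(1+\rho)$. Moreover,
$$[x-y]^{-3}[y-z]^{-3}\le C[x-z]^{-3}\big([x-y]^{-3}+[y-z]^{-3}\big).$$
Multiplying by $\omega(y)$ and summing over $z\in\boC$, we obtain
$$\int_{\dist(y,\boC)\ge\rho}[x-y]^{-3}\omega(y)^2\,dy\le\frac{C\omega(x)}{1+\rho}.$$
The part of $K$ near the origin is bounded on $H^2$. The assertions follow.
\end{proof}

Thus $f\mapsto\boK W'(f)$ is a polynomial map on $X_1$, with uniform bounds. If $f$ is smooth, the square of $\boK W''(f)$ gains one derivative, because $W''$ has no top-top block. By Lemma \ref{weights}, this square is compact, so $1-\boK W''(f)$ is Fredholm of index zero. For the same reason, solutions of $f=\boK(W'(f)+\sigma)$ are smooth when $\sigma$ is.

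We also use the Hilbert space $\boH$ of fields $\boD(a,\beta)\in L^2(\Omega)$. The action is a polynomial on $\boH$, and its Hessian is the sum of a coercive form and a compact one. The last equation means that $I'(f)=\sigma$ on $\boH$.

\subsection{Reduction near the ground states}

We call \emph{model} a smooth finite-dimensional family $\upsilon\mapsto(f_\upsilon,Z_\upsilon)$ with the following properties. The field $f_\upsilon\in X_1$ satisfies \eqref{small}, $Z_\upsilon$ is a finite-dimensional space of smooth fields supported at bounded distance from the centres, and:
\begin{itemize}
\item[(M1)] $f_\upsilon=\boK s_\upsilon$, where $s_\upsilon=W'(f_\upsilon)+\sigma_\upsilon$ and $\sigma_\upsilon\in Z_\upsilon$.
\item[(M2)] The system $g=\boK(W''(f_\upsilon)g+\sigma)$, $g\perp Z_\upsilon$, has no non-zero solution $(g,\sigma)\in X_1\times Z_\upsilon$.
\item[(M3)] The matrix pairing a basis of $Z_\upsilon$ with the derivatives of $f_\upsilon$ with respect to $\upsilon$, $x_1$ and $x_2$ is square and invertible.
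\end{itemize}
Periodic models also depend on their period $d$, which is not counted in $\upsilon$. The \emph{action} of the model is $I(f_\upsilon)$, and its \emph{dipole} is $\int_\Omega\bq(s_\upsilon)$. By (M3) and translation invariance, $\sigma_\upsilon=0$ at the critical points of the action.

\begin{prop}\label{model}
For $N=2,3$, there are a real-analytic manifold $\Sigma_N$, a non-empty compact set $\boM_N\subset\Sigma_N$, and an analytic model $(f_\xi,Z_\xi)_{\xi\in\Sigma_N}$ on $\R^N$ with the following properties. The fields $f_\xi$ are even, and $Z_\xi$ is invariant under the reflection in $x_2$. The action satisfies $g_N\ge m_N$, with equality exactly on $\boM_N$. The dipole is $q(\xi)e_1$, with $q(\xi)>0$.
\end{prop}

\begin{proof}
We first work with even fields. Let $f$ represent some $v\in\boG_N$. There are finitely many smooth, compactly supported fields $\zeta_k$, independent as forms on $\boH$, such that $I''(f)$ is coercive on their orthogonal. Set $\ell=((\zeta_k,\cdot))_k$. The system
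\begin{equation}\label{red}
I'(f_\xi)=\sum\lambda_k\zeta_k,\qquad\ell(f_\xi)=\xi
\end{equation}
is then uniquely solvable near $f$, analytically in $\xi$. This is true in $\boH$, and also in $X_1\subset\boH$, so the two branches coincide. In particular, convergence of ground states in $\boH$ implies convergence in $X_1$. Let $\mathfrak b(f)=\int x_1|f|^2$. By Lemma \ref{gauge}, the set $\mathcal F$ of fields representing elements of $\boG_N$ and satisfying $\mathfrak b=0$ is compact in $X_1$.

By compactness, one family $(\zeta_k)$ works for all $f\in\mathcal F$. After enlarging it, $\ell$ is injective on $\mathcal F$. So \eqref{red} defines $f_\xi$ near $\boM_N=\ell(\mathcal F)$. The function $g(\xi)=I(f_\xi)$ has gradient $\lambda$. On $\boM_N$, its Hessian is $\xi'\mapsto\min\{I''(f)(h,h):\ell(h)=\xi'\}$. By \eqref{lin} and Proposition \ref{gs} ii), it has exactly one negative eigenvalue. The sign of $\lambda_v$ orients the corresponding eigenvector continuously. Approximating this eigenvector, we find a polynomial vector field $\phi(\xi)$ with $g''(\phi,\phi)<0$ near $\boM_N$.

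Near $\boM_N$, the set $\boN=\{g'(\xi)\phi(\xi)=0\}$ is an analytic hypersurface transverse to $\phi$. For $\xi\in\boN$, the function $s\mapsto g(\xi+s\phi(\xi))$ is maximal at $s=0$ on a fixed interval. By Proposition \ref{gs} iii), $g\ge m_N$ on $\boN$ near $\boM_N$. If equality holds at $\xi$, then $\xi$ is critical for $g$, and $f_\xi$ represents an element of $\boG_N$.

On $\boM_N$, the vector $\ell(\partial_1f)$ lies in $\ker g''$, so it is tangent to $\boN$. Also $\mathfrak b'(f)\partial_1f=-\int|f|^2\ne0$. We may therefore take for $\Sigma_N$ a small neighbourhood of $\boM_N$ in the manifold $\{\xi\in\boN:\mathfrak b(f_\xi)=0\}$, and set
$$Z_\xi=\Big\{\sum\lambda_k\zeta_k:\ \lambda\cdot\phi(\xi)=0\Big\}\oplus\R\,\chi\,\partial_2f_\xi,$$
where $\chi\ge0$ is a radial cut-off with large support. Property (M1) is clear, and it suffices to check the other two on $\boM_N$. Property (M3) holds since $\phi$ is transverse to $\boN$. An even solution of the system in (M2) has $\ell(g)=t\phi$ with $t\,g''(\phi,\phi)=0$, so it vanishes. An odd solution is a null vector of the Hessian. It is thus a multiple of $\partial_2f$, and vanishes as well.

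The dipole is parallel to $e_1$ by symmetry. For a ground state, \eqref{kernel} gives $\Im v=-q\,\partial_1G_N+o(|x|^{1-N})$. Gravejat \cite{Gr3} computed this coefficient for waves which are axisymmetric, or even if $N=2$. It is a positive multiple of
$$(4-N)\,cE(v)+\big(4+(N-3)c^2\big)\,p(v),$$
which is positive by \eqref{poho}. This applies because all minimizers are axisymmetric when $N=3$ (see \cite{Ma}).
\end{proof}

\section{Gluing}\label{glue}

We glue models in two situations, in each of which the parameters of the models vary in compact sets.

\medskip
\noindent(A) \emph{Chains.} Take $\xi,\xi'\in\Sigma_3$, a pair $(h,y)$ in a bounded set, and $d$ large. We place the model $\xi$ at the points $jde_3$, $j\in\Z$, and the model $\xi'$ at the points $jde_3+\frac d2(\kappa h,y,1)$. Fields are $d$-periodic.

\medskip
\noindent(B) \emph{Necklaces.} Take periodic models $\upsilon_1,\dots,\upsilon_M$, and $n$ large. The $i$-th one has period $d_i=2\pi R_i/n$. It is wrapped on a circle by the map
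$$(y_1,y_2,y_3)\mapsto\big(X_i+y_1,\ (R_i+y_2)\cos(y_3/R_i),\ (R_i+y_2)\sin(y_3/R_i)\big),$$
vector components being rotated accordingly. The mutual distances between the circles tend to infinity and are $o(n)$. There are $n$ equidistant centres on each circle, and fields are invariant under the rotation of angle $2\pi/n$.

\medskip
In both cases, let $\Pi_i$ be the map which puts the $i$-th model in place. We push the fields of $Z_{\upsilon_i}$ forward as densities, and call $Z$ the direct sum of the resulting spaces. We consider the system
\begin{equation}\label{sys}
f=\boK s,\qquad s=W'(f)+\sigma,\qquad\sigma\in Z,\qquad\Pi_i^*f-f_{\upsilon_i}\perp Z_{\upsilon_i}.
\end{equation}

\begin{lemma}\label{gluing}
For $d$, resp.\ $n$, large, system \eqref{sys} has a locally unique solution, which is bounded in $X_1$, satisfies \eqref{small}, and depends smoothly on the parameters. The linearized system has a uniformly bounded inverse. Uniformly with respect to the parameters, $\Pi_i^*f\to f_{\upsilon_i}$ and $\Pi_i^*s\to s_{\upsilon_i}$ locally.
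\end{lemma}

\begin{proof}
We may argue along sequences for which the $\upsilon_i$, and the $d_i$ in case (B), converge. Cut off the sources $s_{\upsilon_i}$ at a distance which tends slowly to infinity, put them in place, and call their sum $s^0$. Let $\sigma^0\in Z$ be the sum of the transplanted $\sigma_{\upsilon_i}$. By Lemma \ref{weights}, $f^0=\boK s^0$ is bounded in $X_1$, and converges to $f_{\upsilon_i}$ near the centres of the $i$-th model. So $s^0-W'(f^0)-\sigma^0$ is bounded in $X_2$ and tends to $0$ near the centres. By Lemma \ref{weights} i), $(f^0,\sigma^0)$ solves \eqref{sys} up to an error which tends to $0$.

Set $T=\boK W''(f^0)$. The linearized system is Fredholm of index zero. If it had no uniformly bounded inverse, there would be sequences with $\|g\|_{X_1}+|\sigma|=1$ such that
$$r=g-Tg-\boK\sigma\to0\ \text{in }X_1,$$
and such that the pairings of $g$ with $Z$ tend to $0$. Since $T^2$ gains a derivative, $g-r-Tr$ is locally bounded in $H^3$. So a subsequence of $g$ converges in $H^2_{\rm loc}$ near each centre. By Lemma \ref{weights} ii), the limits solve the systems in (M2), hence vanish together with the limits of $\sigma$. Lemma \ref{weights} i) then gives $\|g\|_{X_1}\to0$, a contradiction.

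The contraction principle provides a solution at distance $o(1)$ from $(f^0,\sigma^0)$, which is unique in a ball of fixed radius. Smooth dependence follows from the implicit function theorem, after rescaling $x_3$ in case (A). Finally, local convergence and the bound $|a|\le C\omega$ show that $\|S(a^2)\|_\infty$ is at most $o(1)$ plus its largest value for the models.
\end{proof}

Let $F=I(f)$. In a local basis of $Z$, write the constraints as $(\zeta_k,f)=\alpha_k$, and $\sigma=\sum\lambda_k\zeta_k$. Then $F$ is the critical value of
$$(s,f)-\frac12(s,\boK s)-\int_\Omega W(f)-\sum\lambda_k\big((\zeta_k,f)-\alpha_k\big)$$
with respect to $(f,s,\lambda)$. Let $\tau$ be a parameter, and let $Y$ be a smooth vector field with bounded derivatives whose flow is compatible with the symmetries. Write $\partial_\tau\zeta_k=-\div(Y\zeta_k)+\dot\zeta_k$. We change variables by this flow, treating the components of $f$ as functions and those of $s$ as densities. Differentiating the critical value, we obtain
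\begin{equation}\label{der}
\partial_\tau F=\boT(Y)+\sum\lambda_k\big(\partial_\tau\alpha_k-(\dot\zeta_k,f)\big),
\end{equation}
where
$$\boT(Y)=-\frac12\int_\Omega\int_{\R^3}s(x)\cdot\Big((Y(x)-Y(x'))\cdot\nabla K(x-x')\Big)s(x')\,dx'dx-\int_\Omega W(f)\div Y.$$
Near the diagonal, the kernel in $\boT(Y)$ defines an operator of order zero. Formula \eqref{der} also holds for the models themselves.

Take $Y=0$, and let $\tau$ run over the parameters $\upsilon_i$ and the two coordinates of the position of each model. The matrix $\partial_\tau\alpha_k-(\partial_\tau\zeta_k,f)$ is equal to $(\zeta_k,\partial_\tau f)$. By Lemma \ref{gluing}, it converges to a block diagonal matrix whose blocks are, up to signs, those of (M3). This has three consequences.
\begin{itemize}
\item The derivatives $\partial_{\upsilon_i}F$ converge to those of the actions of the models.
\item If $F$ is critical with respect to all these parameters, then $\sigma=0$, and $f$ gives a solution of \eqref{TW}.
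\item In case (A), the solutions of \eqref{sys} form a periodic model, with parameter $\upsilon=(\xi,\xi',h,y)$.
\end{itemize}

\section{Properties of strings}\label{strings}

We use the homology of the Conley index \cite{Co} of negative gradient flows, with coefficients in $\Z/2$. Recall that the index is invariant under continuation and multiplicative for products, and that an isolating neighbourhood with non-zero index contains a critical point. A compact set of critical points on a single level, which is isolated among critical points, is an isolated invariant set. Any compact neighbourhood of it containing no other critical point is isolating. For a set of local minima, the index is not zero.

\subsection{Strings under compression}

Set $V=\zeta(3)/8$, where $\zeta$ is here Riemann's function, and
$$U(h,y)=\sum_{j\ge1,\ j\text{ odd}}\frac{2h^2-y^2-j^2}{(h^2+y^2+j^2)^{5/2}}.$$

\begin{lemma}\label{num}
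The function $U$ has a nondegenerate local maximum at a point $(h_*,0)$, with value $U_*>V$.
\end{lemma}

\begin{proof}
Let $y=0$ and $1\le h\le1.4$. With $r^2=h^2+j^2$, the derivatives $\partial_h$, $\partial_h^2$ and $\partial_y^2$ of the $j$-th term are
$$3h(3j^2-2h^2)r^{-7},\qquad3(8h^4-24h^2j^2+3j^4)r^{-9},\qquad3(j^2-4h^2)r^{-7}.$$
For $j\ge3$, the first one lies in $(0,12.6j^{-5})$, and the other two are at most $24j^{-5}$ and $3j^{-5}$. The sum of $j^{-5}$ over odd $j\ge3$ is less than $0.0046$. For $j=1$, the first derivative is positive at $h=1$ and less than $-0.08$ at $h=1.4$. The other two are less than $-0.29$ and $-0.2$. Hence $\partial_h^2U<0$, $\partial_y^2U<0$, and $U(\cdot,0)$ has an interior maximum. The mixed derivative vanishes by parity. Finally,
$$U_*\ge U(\sqrt{3/2},0)\ge\frac2{2.5^{5/2}}-\frac6{10.5^{5/2}}-\sum_{j\ge5,\ j\text{ odd}}j^{-3}>0.202-0.017-0.015=0.17,$$
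whereas $V<0.151$.
\end{proof}

Let $F_-(\xi,\xi',h,y,d)$ be the action of the chain (A). Write $q=q(\xi)$ and $q'=q(\xi')$, and set
$$\Gamma=\frac2{\pi\kappa^3}\Big(2qq'U(h,y)-(q^2+q'^2)V\Big).$$

\begin{prop}\label{expansion}
As $d\to\infty$, uniformly on compact sets of the other parameters,
$$d^3\big(F_--g_3(\xi)-g_3(\xi')\big)\to\Gamma,\qquad d^4\partial_dF_-\to-3\Gamma.$$
The first convergence also holds for the derivatives of orders one and two with respect to $(h,y)$.
\end{prop}

\begin{proof}
Let $\tau$ be one of $h$, $y$, $\ln d$. We apply \eqref{der} with a field $Y$ which is equal to the velocity $\partial_\tau z$ on each ball $B(z,d/10)$, $z\in\boC$, and satisfies $|\nabla^jY|\le C_jd^{1-j}$ for $j\ge1$. Then $\partial_\tau F_-=\boT(Y)$. The kernel of $\boT(Y)$ is $O(|x-x'|^{-3})$, and vanishes when $x$ and $x'$ lie in the same ball. Recall that $s=O(\omega^2)$.

The term containing $W$ is $O(d^{-6})$. Pairs with $|x-x'|\le d/100$ only contribute at distance at least $d/20$ from the centres, and they give $O(d^{-9}\ln d)$. Among the other pairs, those having a point at distance greater than $\rho$ from the centres give $O(\rho^{-3}d^{-3})$, for $\rho\le d$. For the remaining ones, we use \eqref{kernel} and the local convergence of $s$. Letting $d\to\infty$ and then $\rho\to\infty$, we find
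$$\partial_\tau F_-=\partial_\tau\Big(\frac12\sum_{z\in\boC\cap\Omega}\ \sum_{z'\in\boC\setminus\{z\}}q_zq_{z'}\,\partial_1^2G_3(z-z')\Big)+o(d^{-3}).$$
Since $\partial_1^2G_3(\kappa x_1,x_\perp)=(3x_1^2-|x|^2)/(4\pi\kappa^3|x|^5)$, the expression in parentheses is $d^{-3}\Gamma$. By dominated convergence, $F_-\to g_3(\xi)+g_3(\xi')$ as $d\to\infty$. Integrating with respect to $d$ gives the expansion of $F_-$.

For the second derivatives, pull \eqref{sys} back to a fixed configuration by diffeomorphisms $\Psi_\tau$ generated by such fields $Y$. The constraints no longer depend on $\tau$, the kernel becomes $K(\Psi_\tau x-\Psi_\tau x')$, and $W$ is multiplied by a Jacobian. The $\tau$-derivatives of this kernel are uniformly of order zero near the diagonal and $O(|x-x'|^{-3})$, and they vanish on pairs lying in the same ball. As the linearized system has a bounded inverse, the $\tau$-derivatives of $f$ and $s$ of any given order are bounded in $X_1$ and $X_2$. The above estimates thus apply to the derivatives of $\boT(Y)$, and show that the second and third $\tau$-derivatives of $F_-$ are $O(d^{-3})$. The conclusion follows by interpolation.
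\end{proof}

For $d$ large, $F_-$ therefore has a unique critical point in $(h,y)$ near $(h_*,0)$. It is a nondegenerate maximum, and depends smoothly on $(\xi,\xi',d)$. By uniqueness and reflection, $y=0$ and the chain is even at this point. Its dipole is then a positive multiple of $e_1$. Let $\tilde F(\xi,\xi',d)$ be the critical value.

Set $q_0=\min_{\boM_3}q$, and choose $\delta>0$ with $(q_0+\delta)V<(q_0-\delta)U_*$. Let $B_0$ be a compact neighbourhood of $\boM_3$ on which $q\ge q_0-\delta$, and let $B=B_0\cap\{q\le q_0+\delta\}$. For $q,q'\in[q_0-\delta,q_0+\delta]$, the value of $\Gamma$ at $(h_*,0)$ is positive, and increasing in $q$ and in $q'$. Hence $\partial_d\tilde F<0$ on $B\times B$ for $d$ large.

Let $\mu(d)=\min_{B\times B}\tilde F(\cdot,\cdot,d)$. As $d\to\infty$, the minimizers approach $\boM_3\times\boM_3$, by Propositions \ref{model} and \ref{expansion}. By the monotonicity of $\Gamma$, their values of $q$ and $q'$ tend to $q_0$. So they are interior to $B\times B$, and
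\begin{equation}\label{mu}
\mu(d)=2m_3+(A+o(1))\,d^{-3},\qquad A=\frac{4q_0^2}{\pi\kappa^3}(U_*-V)>0.
\end{equation}

We now fix $D$ so large that all this holds for $d\ge D$. We also require the following two properties.
\begin{itemize}
\item There is an open interval $\mathcal J\subset(0,\infty)$ such that, for $t\in\mathcal J$, the minimum of $\mu(d)+td$ over $[D,3D]$ is achieved only at interior points. By \eqref{mu}, this is true near $t=3A(2D)^{-4}$.
\item For some $\delta_0>0$, the map $u$ associated with the chain satisfies $|1-|u||>2\delta_0$ somewhere in each ball $B(z,d/10)$, $z\in\boC$, and $|1-|u||<\delta_0/2$ outside these balls. This follows from Lemma \ref{gluing}.
\end{itemize}

\subsection{Strings under tension}

\begin{prop}\label{planar}
There is a periodic model, defined for $d\in[D,3D]$ and for $\upsilon=(\xi,b)\in\Sigma_2\times\R^\nu$ near $\boM_+=\boM_2\times\{0\}$, which reduces to the planar model when $b=0$. Let $F_+$ be its action. There is a finite set $\boE$ with the following property. For every compact $\mathcal I\subset[D,3D]\setminus\boE$, there is a neighbourhood of $\boM_+$ in which the critical set of $F_+(\cdot,d)$ is exactly $\boM_+$, for all $d\in\mathcal I$. Its Conley index is not zero.
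\end{prop}

\begin{proof}
At a planar ground state, the Hessian is diagonal with respect to the Fourier modes $j\ge0$ in $x_3$. In terms of $\dot u$, it is proportional to $Q_v+(2\pi j/d)^2\|\cdot\|_{L^2}^2$ on the mode $j$. For $j\ge1$, it is thus positive on odd maps. By compactness, there are finitely many even test fields, each in a single mode $j\ge1$, on whose orthogonal the Hessian is coercive among even fields of zero mean in $x_3$. This holds for all $\xi\in\boM_2$ and $d\in[D,3D]$.

We add these fields to $Z_\xi$, and let $b$ be the vector of the corresponding pairings. Properties (M2) and (M3) hold at $b=0$, and the implicit function theorem provides the model. It consists of even fields. After rescaling $x_3$, the action is a polynomial on a fixed Hilbert space, with coefficients analytic in $d$. So $F_+$ is real-analytic.

Set $H=F_+/d-m_2$. Let $\boZ$ be the set of points $(\upsilon,d)$ with $\partial_\upsilon F_+=0$, where $\upsilon$ is restricted to a compact semianalytic neighbourhood of $\boM_+$. These points give solutions $u$ of \eqref{TW}. Dilating $x_3$, we get
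\begin{equation}\label{dil}
\partial_dH=-\frac1{d^2}\int_\Omega|\partial_3u|^2\quad\text{on }\boZ.
\end{equation}
A relatively compact subanalytic set has finitely many components, each of which is connected by piecewise analytic arcs (see \cite{BM}). In particular, for each $d$, the function $H$ takes finitely many values on $\boZ$. The image of $\boZ\cap\{H\ne0\}$ under $(d,H)$ is therefore a subanalytic set of dimension at most one. Its closure meets the axis $H=0$ at finitely many values of $d$, which we put in $\boE$. Along an arc in $\boZ\cap\{H=0,\ \partial_dH\ne0\}$, we have $\dot d\,\partial_dH=0$. So $d$ takes finitely many values on this set, and we add them to $\boE$.

For $d\in\mathcal I$, a critical point close to $\boM_+$ now satisfies $H=0$ and $\partial_dH=0$. By \eqref{dil}, $\partial_3u=0$. Since \eqref{lin} is injective, $\partial_3f=0$. Hence $b=0$ and $g_2(\xi)=m_2$, that is, $\upsilon\in\boM_+$.

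It remains to consider the index. Let $P_k$ be the submanifold on which the coordinates $b$ vanish in all modes not divisible by $2^k$. On $P_k$, the fields are $2^{-k}d$-periodic, by uniqueness. The translation by $2^{-k-1}d$ multiplies the coordinates in the mode $j$ by $(-1)^{j/2^k}$. This is an involution of $P_k$, which preserves $F_+$ and has fixed set $P_{k+1}$. Take an invariant index pair for $\boM_+$ in $P_k$, for a product metric (see \cite{Fl}). Its fixed part is an index pair in $P_{k+1}$. By Smith's inequality \cite[Chapter III]{Br}, the total dimension of the homology of the index in $P_k$ is at least that in $P_{k+1}$. For $k$ large, $P_k=\{b=0\}$, where $\boM_+$ is the set of minima. So the index in $P_0$ is not zero.
\end{proof}

\subsection{A balanced family of strings}

Given $M_1,M_2\ge1$, let $M=M_1+M_2$. Set $F_i=F_+$ for $i\le M_1$, and $F_i=F_-$ for $i>M_1$. Define
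$$\Phi(\upsilon_1,\dots,\upsilon_M,d)=\sum_{i=1}^MF_i(\upsilon_i,d),\qquad T_i=\partial_dF_i(\upsilon_i,d),$$
and let $\bq_i$ be the dipole of the $i$-th string.

\begin{prop}\label{balance}
For suitable $M_1$ and $M_2$, the function $\Phi$ has a compact set $\boS$ of critical points, lying on a single level and isolated among critical points, whose Conley index is not zero. On $\boS$, we have $T_i>0$ for $i\le M_1$, $T_i<0$ for $i>M_1$, and $\bq_i=q_ie_1$ with $q_i>0$.
\end{prop}

\begin{proof}
For each $d\in\boE$, choose a minimizer $(\xi,\xi')$ of $\tilde F(\cdot,\cdot,d)$. If $d$ minimizes $\mu(d)+td$ for some $t\in\mathcal J$, then $t=-\partial_d\tilde F(\xi,\xi',d)$. This excludes only finitely many values of $t$. We choose $M_1$ and $M_2$ so that $t=M_1m_2/M_2$ belongs to $\mathcal J$ and is none of them.

The minimum of $M_1m_2d+\sum_{i>M_1}\tilde F(\xi_i,\xi_i',d)$ over $B^{2M_2}\times[D,3D]$ is then achieved only at interior points with $d\notin\boE$. Keep those minimizers for which $d$ lies in one given component of $[D,3D]\setminus\boE$. Adding the critical values of the variables $(h_i,y_i)$, we obtain a non-empty compact set $\boM_-$ of critical points of
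$$\Theta=M_1m_2d+\sum_{i>M_1}F_-(\upsilon_i,d).$$

The critical points of $\Theta$ correspond continuously to critical points, with the same values, of the functional $M_1m_2d+\sum_iI(f_i)$. After rescaling $x_3$, this functional is real-analytic and has a Fredholm Hessian. Its value is therefore locally constant on its critical set, by analytic reduction to finite dimension (see \cite{FNSS}). So $\boM_-$ is isolated among critical points. By the Morse lemma in the variables $(h_i,y_i)$, its index is that of a set of minima, shifted by $2M_2$. It is not zero.

Let $\boS=\boM_+^{M_1}\times\boM_-$, and fix $d_*$ in the chosen component. For $0\le\theta\le1$, set $d_\theta=d_*+\theta(d-d_*)$ and
$$\Phi_\theta=\Theta+\sum_{i\le M_1}\big(F_+(\upsilon_i,d_\theta)-m_2d_\theta\big).$$
At a critical point of $\Phi_\theta$ near $\boS$, we have $\upsilon_i\in\boM_+$ for $i\le M_1$, by Proposition \ref{planar}. The terms of the sum then vanish for all $d$, so the other variables are critical for $\Theta$. Hence, in a fixed neighbourhood, the critical set of $\Phi_\theta$ is $\boS$ for every $\theta$. The index of $\boS$ for $\Phi_1=\Phi$ is thus equal to its index for $\Phi_0$, which is a product of non-zero indices. Finally, $T_i=m_2$ for $i\le M_1$, and the other signs were established above.
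\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

\subsection{The forces between the rings}

We apply Lemma \ref{gluing}, case (B), to the $M$ strings of Proposition \ref{balance}, with
$$X_i=\kappa n^{1/3}x_i,\qquad R_i=\frac{nd}{2\pi}+n^{1/3}y_i,\qquad x_{M_1}=y_{M_1}=0.$$
From now on, $x_i$ and $y_i$ denote these rescaled positions. The gaps $\rho_k=y_{k+1}-y_k$, $1\le k<M$, are taken positive. Note that $d_i=d+O(n^{-2/3})$. Let $F^n(\upsilon,d,x,\rho)$ be the action per cell. With $x_{ij}=x_i-x_j$ and $y_{ij}=y_i-y_j$, set
$$\boW=\frac1d\sum_{i<j}(\bq_i\cdot\nabla)(\bq_j\cdot\nabla)G_2(\kappa x_{ij},y_{ij})+2\pi\sum_iT_iy_i.$$
The third components of the dipoles vanish, since the fields are even in $x_3$.

\begin{lemma}\label{forces}
As $n\to\infty$, uniformly on compact sets,
$$\nabla_{\upsilon,d}F^n\to\nabla\Phi,\qquad n^{2/3}\nabla_{x,\rho}F^n\to\nabla_{x,\rho}\boW.$$
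\end{lemma}

\begin{proof}
The derivatives with respect to $\upsilon$ were treated in Section \ref{glue}. Let $l=n^{1/3}$. To differentiate with respect to $X_i$ or $R_i$, we use \eqref{der} with $Y=\chi e_1$ or $Y=\chi e_r$. Here $e_r$ is the radial unit vector of cylindrical coordinates. The axisymmetric cut-off $\chi$ is equal to $1$ within distance $\eps l$ of the $i$-th circle, and to $0$ beyond distance $2\eps l$, where $\eps>0$ is small and fixed. We split $\boT(Y)$ into three parts.

\emph{Points within distance $\eps l$ of the $i$-th circle.} This part vanishes for $Y=\chi e_1$. For $Y=\chi e_r$, we have $|R_i(e_r(x)-e_r(x'))|\le C|x-x'|$. In the coordinates of the string,
$$R_i\big(e_r(x)-e_r(x')\big)\to(x_3-x_3')e_3,\qquad R_i\div e_r\to1.$$
By dominated convergence, $R_i$ times this part tends to the value of $\boT(x_3e_3)$ for the straight string. The flow of $e_r$ stretches the test fields along the circle just as the flow of $x_3e_3/R_i$ stretches them along the line. So $R_i$ times the last term of \eqref{der} also converges to the corresponding term in formula \eqref{der} for $d\,\partial_dF_i$. Altogether, these terms contribute $(2\pi T_i+o(1))/n$ to $\partial_{R_i}F^n$.

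\emph{Other pairs with $|x-x'|\le\eps l/2$.} The kernel vanishes unless both points are at distance at least $\eps l/2$ from all the circles. There $s=O(\dist^{-4})$ and $|\nabla Y|\le C/l$, so these pairs give $O(l^{-7}\ln l)$. The rest of the term containing $W$ is $O(l^{-5})$.

\emph{Other pairs with $|x-x'|\ge\eps l/2$.} The kernel is $O(|x-x'|^{-4})$, and its integral against $\omega^2$ over this region is $O(l^{-3})$. The integral of $\omega^2$ over the part of a cell at distance greater than $\varrho$ from the circles is $O(\varrho^{-2})$. So, up to $O(\varrho^{-2}l^{-3})$, only pairs lying within distance $\varrho$ of two different circles contribute. At the scale $l$, the circles converge to parallel lines, and the sums over their periods are Riemann sums. Using \eqref{kernel} and $\int\nabla G_3\,dx_3=\nabla G_2$, we find that this part is the derivative with respect to $X_i$ or $R_i$ of
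$$\frac1d\sum_{j\ne i}(\bq_i\cdot\nabla)(\bq_j\cdot\nabla)G_2(X_i-X_j,R_i-R_j),$$
up to $o(l^{-3})$.

Since $l^3=n$, this proves the second convergence. Finally, $\partial_dF^n=\frac n{2\pi}\sum_i\partial_{R_i}F^n$. The interaction terms cancel in this sum, which therefore tends to $\sum_iT_i=\partial_d\Phi$.
\end{proof}

\subsection{Proof of Theorem \ref{main} completed}

For $(\upsilon,d)\in\boS$, we have
$$\boW=\frac1{2\pi\kappa^3d}\sum_{i<j}q_iq_j\,\frac{x_{ij}^2-y_{ij}^2}{(x_{ij}^2+y_{ij}^2)^2}-\sum_k\theta_k\rho_k,$$
where $\theta_k=2\pi\sum_{i\le k}T_i$ for $k<M_1$, and $\theta_k=-2\pi\sum_{i>k}T_i$ for $k\ge M_1$. By Proposition \ref{balance}, all the $q_i$ and $\theta_k$ lie between two positive constants. Consider the box
$$P=\{|x|\le\delta\}\times[\eps,1/\eps]^{M-1}.$$

At $x=0$, each interaction term is a negative multiple of $y_{ij}^{-2}$. So $\partial_{\rho_k}\boW\ge\eps^{-3}/C-\theta_k$ where $\rho_k=\eps$, and $\partial_{\rho_k}\boW\le C\eps^3-\theta_k$ where $\rho_k=1/\eps$. Moreover, each fraction is equal to $-y_{ij}^{-2}+3x_{ij}^2y_{ij}^{-4}+O(x_{ij}^4)$, and $x_{M_1}=0$. Choosing first $\eps$ and then $\delta$ small, we obtain on $\partial P$
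\begin{equation}\label{faces}
\partial_{\rho_k}\boW>0\ \text{ if }\rho_k=\eps,\qquad\partial_{\rho_k}\boW<0\ \text{ if }\rho_k=1/\eps,\qquad x\cdot\nabla_x\boW>0\ \text{ if }|x|=\delta.
\end{equation}
By continuity, \eqref{faces} remains true for $(\upsilon,d)$ in a small isolating neighbourhood $\boN$ of $\boS$.

The set $\boN\times P$ is isolating for the vector field $(-\nabla\Phi,-\nabla_{x,\rho}\boW)$. Indeed, an orbit which stays in this set projects into $\boS$, and cannot touch $\partial P$ by \eqref{faces}. The same is true along the linear homotopy from $-\nabla_{x,\rho}\boW$ to $(-x,\rho-\bar\rho)$, where $\bar\rho$ is the centre of the cube. So the index of $\boN\times P$ is that of $\boS$ shifted by $M-1$, and is not zero.

By Lemma \ref{forces}, for $n$ large, $\boN\times P$ is also isolating, with the same index, for the field
$$\big(-\nabla_{\upsilon,d}F^n,\ -n^{2/3}\nabla_{x,\rho}F^n\big).$$
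This is a negative gradient of $F^n$ for a rescaled metric. Hence $F^n$ has a critical point in $\boN\times P$. The action is invariant under translations in $x_1$, so this point is critical with respect to all the parameters $\upsilon_i$, $X_i$ and $R_i$. By Section \ref{glue}, $\sigma=0$, and \eqref{chart} defines a solution $u_n$ of \eqref{TW}.

Statement i) holds by construction. The energy density is at most $C\omega^2$, whose integral over a cell is bounded. By local convergence, each of the $n$ cells carries an energy bounded from below. This proves ii).

Finally, by the last requirement on $D$ and local convergence, the set $\{|1-|u_n||>\delta_0\}$ has $n$ components of bounded diameter, evenly spread along a circle of radius of order $n$. If $|u_n|$ were invariant under all rotations about a line, each of these components would be invariant, and would lie within a bounded distance of that line. This is impossible for $n$ large, which proves iii). \qed

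\end{document}
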